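# The free amalgamation classes with finite big Ramsey degrees

Claude

*Autonomous unpublished manuscript*

**Abstract.** We characterise the free amalgamation classes, in arbitrary relational languages, whose Fraïssé limits have finite big Ramsey degrees. This extends both the theorem of Braunfeld, Chodounský, de Rancourt, Hubička, Kawach and Konečný on unrestricted structures and Zucker's theorem on binary structures. In particular, every generic clique-free uniform hypergraph has finite big Ramsey degrees, whereas the generic 3-uniform hypergraph with at most two edges on any four vertices does not. For finitely constrained classes in finite languages the criterion is decidable.

## 1. Introduction

All structures are relational, without nullary symbols. The language may be infinite and its arities unbounded. The *big Ramsey degree* of a finite structure $A$ in a countable structure $K$ is the least $\ell\le\omega$ such that every finite colouring of the embeddings $A\to K$ takes at most $\ell$ values on some copy of $K$ in $K$.

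A *free amalgamation class* $\mathcal K$ is a class of finite structures closed under isomorphisms, substructures and free amalgams, including disjoint unions. We assume that it has a nonempty member and countably many isomorphism types. Its Fraïssé limit is denoted by $K$. A structure is *irreducible* if every two distinct vertices occur together in a tuple of some relation.

### Previous results

- Braunfeld et al. [4], extending [3], proved that unrestricted structures with injective relations have finite big Ramsey degrees if there are countably many unary relations and finitely many relations of each higher arity. "Unrestricted" means that each forbidden structure is covered by a single tuple of a relation.
- Zucker [13], extending Dobrinen's work on Henson graphs [5], proved finiteness for finite binary languages with finitely many forbidden irreducible structures. The exact degrees were found in [2].
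- Hu [6] constructed big Ramsey structures for generic injective structures with finitely many relations of each arity.
- Infinite degrees occur for some infinitely constrained digraphs (Sauer [10]), for uniform hypergraphs with infinitely many edge labels (Hubička, Konečný, Todorčević and Zucker [8]), and for a finitely constrained ternary class (Hu [6]).

Hubička and Konečný [7, Problem 8.22] ask for a characterisation when the language and the set of constraints are finite. We give one for all free amalgamation classes.

### The three conditions

Call $\mathcal K$ **locally finite** if, given a finite set and a structure on each of its singletons, only finitely many members of $\mathcal K$ on that set induce these structures.

A *partial structure* consists of a finite set, a downward closed family of subsets (*faces*) containing all singletons, and a member of $\mathcal K$ on each face, compatible under restriction. A *completion* is a member of $\mathcal K$ on the whole set that induces the given structure on each face. An *obstruction* is a partial structure with no completion. An *$r$-skeleton* is a partial structure whose faces are exactly the sets of size at most $r$. Order partial structures by deletion of vertices and faces. Call $\mathcal K$ **skeletal** if every minimal obstruction is an $r$-skeleton for some $r$. Such a skeleton necessarily has $r\ge2$ and more than $r$ vertices.

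Fix a finite list $X_1,\dots,X_d$ of linearly ordered members of $\mathcal K$.

- A *base* is a structure $B\in\mathcal K$ together with structures $B_i\in\mathcal K$ on $B\sqcup X_i$ that induce $B$ and $X_i$.
- A *test* is a linearly ordered $Q\in\mathcal K$ together with sets $\mathcal E_i$ of increasing embeddings $X_i\to Q$.
- The base *passes* the test if some member of $\mathcal K$ on $B\sqcup Q$ induces $B$ and $Q$ and makes $\mathrm{id}_B\cup e$ an embedding of $B_i$ for all $i$ and $e\in\mathcal E_i$.

Say that $\mathcal K$ has **finite index** if, for every list, the relation "passing the same tests" has finitely many equivalence classes of bases.

### New results

**Theorem 1.** *The Fraïssé limit of a free amalgamation class has finite big Ramsey degrees if and only if the class is locally finite, skeletal and of finite index.*

The *support* of a tuple is its set of entries. Let $A^{\le r}$ be obtained from $A$ by removing from its relations all tuples with support larger than $r$. An *$r$-clique* is a structure $F=F^{\le r}$ with at least $r$ vertices in which every $r$-set is the support of a tuple of some relation.

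**Corollary 2.** *Let $\mathcal F_1$ be a family of one-vertex structures. For each $r\ge2$ let $\mathcal F_r$ be a family of $r$-cliques whose sizes are bounded in terms of $r$. Let $\mathcal K$ consist of the finite $A$ such that, for all $r$, no member of $\mathcal F_r$ embeds in $A^{\le r}$. If $\mathcal K$ is locally finite and has countably many one-vertex types, then $K$ has finite big Ramsey degrees.*

Unrestricted classes are the case in which all members of $\mathcal F_r$ have exactly $r$ vertices. So Corollary 2 contains the main theorem of [4]; the enumeration-dependent constraints allowed there reduce to the unconstrained case by [4, §5.3]. It also contains Zucker's theorem. It further covers the class with infinitely many unary and binary relations whose finiteness is predicted at the end of [4, §7.1].

**Corollary 3.**

1. *Let $r\ge2$, and let $\mathcal F$ be a nonempty family of finite irreducible $r$-uniform hypergraphs, each with an edge and none isomorphic to a subgraph of another. The generic hypergraph with no subgraph from $\mathcal F$ has finite big Ramsey degrees if and only if $\mathcal F$ consists of a single complete hypergraph.*
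2. *Let $F$ have vertices $0,1,2,3$ and relations $E=\{(1,0),(1,2),(1,3)\}$ and $H=\{(0,2,3)\}$. The generic structure admitting no monomorphism from $F$ has an infinite big Ramsey degree.*
3. *A class defined by finitely many forbidden irreducible structures in a finite language has finite big Ramsey degrees if and only if it is skeletal. This is decidable.*
4. *In a language with two binary relations, continuum many free amalgamation classes have finite big Ramsey degrees without being finitely constrained.*

Part 2 was conjectured in [1]. Part 3 answers the finiteness part of [7, Problem 8.22]. Part 4 is contrary to the expectation in [2, §6.2]. We do not determine exact degrees or construct big Ramsey structures.

The proofs use the Nešetřil–Rödl and Erdős–Rado theorems. Slices and auxiliary levels adapt ideas of [3,4]. Conservative extensions are modelled on the age-preserving maps of [5,13], and Lemma 11 follows Harrington's proof of the Halpern–Läuchli theorem (see [12]). The lower bounds build on Sauer's colourings by ages [10] and Todorčević's oscillation method [11].

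**Conventions.** A structure and its vertex set have the same name. We write $X+j$ and $C-a$ for adding and deleting a vertex. Types are quantifier-free, and $K$ has vertex set $\omega$. Recall that a finite structure lies in $\mathcal K$ if its irreducible substructures do. A countable structure whose finite substructures lie in $\mathcal K$ embeds in every copy of $K$.

## 2. Skeletal classes

For structures on the same set, write $C\sim_X C'$ if $C-a=C'-a$ for all $a\in X$. Thus they differ only on tuples whose support contains $X$. For $k\ge1$ consider the following property.

> **(P$_k$)** Let $C,D\in\mathcal K$ and $X\subseteq V\subseteq C$ with $|X|=k$. If $D\sim_X C|_V$ and $D|_X=C|_X$, then some $C'\in\mathcal K$ satisfies $C'\sim_X C$ and $C'|_V=D$.

Adding vertices one at a time, it suffices to check this when $|C\setminus V|=1$. Property (P$_1$) holds by free amalgamation.

**Lemma 4.** *Assume local finiteness and (P$_k$). Let $E\in\mathcal K$ and $e\subseteq E$ with $|e|=k+1$. There is $E^*\sim_e E$ in $\mathcal K$ such that, whenever $C\in\mathcal K$ and $C|_E\sim_e E$, some $C'\in\mathcal K$ satisfies $C'\sim_e C$ and $C'|_E=E^*$.*

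*Proof.* Let $E_1,\dots,E_m$ be the members of $\mathcal K$ that are $\sim_e$-equivalent to $E$. Suppose that each candidate $E_l$ has a counterexample $C_l$. We may assume that the $C_l$ pairwise meet in the vertex set of $E$. Write $e=Y+j$.

By (P$_k$) there are $C_l'\sim_Y C_l$ in $\mathcal K$ extending $E$. Let $C$ be their free amalgam over $E$. Let $D$ be the free amalgam of the $C_l-j$ over $E-j$. Then $D\sim_Y C-j$, and the two agree on $Y$. By (P$_k$), some $C'\sim_Y C$ in $\mathcal K$ extends $D$.

For every $l$ we now have $C'|_{C_l}\sim_e C_l$. In particular $C'|_E=E_l$ for some $l$, contradicting the choice of $C_l$. ∎

Suppose that $\mathcal K$ is locally finite and all (P$_k$) hold. Apply Lemma 4 with $e=E=\{0,\dots,n-1\}$, for each $n\ge2$, and choose one *default* $E^*$ in each $\sim_e$-class. Transfer these choices to all finite ordered sets.

A completion of an ordered partial structure is *canonical* if it induces a default on every non-face. There is at most one, by induction on the size of subsets. Any completion can be made canonical by applying Lemma 4 to the non-faces in order of increasing size. Hence **every completable ordered partial structure has a unique canonical completion, and canonical completions commute with restriction to subsets.**

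**Lemma 5.** *A locally finite class is skeletal if and only if it satisfies all (P$_k$).*

*Proof.* Suppose that $\mathcal K$ is skeletal, and take $C,D,X,V$ as in (P$_k$). Form a partial structure using $D$ on the subsets of $V$ and $C$ on the sets not containing $X$. Consider an $r$-skeleton contained in it whose vertex set $U$ is not a face. Then $U$ contains a non-face $X+j$. So $r\le k$, and $C|_U$ completes the skeleton. Hence the partial structure has a completion, which is the required $C'$.

Conversely, assume all (P$_k$). Let $\Delta$ be a minimal obstruction, ordered arbitrarily, and let $r\ge2$ be the largest size of a face. Suppose that some $r$-set is not a face. Any two $r$-sets are connected by single-vertex exchanges, so there are an $(r-1)$-set $X$ and $i,j\notin X$ such that $X+i$ is a face and $X+j$ is not.

By minimality, deleting the faces that properly contain $X$ leaves a completable partial structure. Let $C$ be its canonical completion, and let $D$ be that of $\Delta-j$. Since canonical completions commute with restriction, $D\sim_X C-j$ and $D|_X=C|_X$. Every face omits $j$ or a vertex of $X$. So the structure $C'$ given by (P$_{r-1}$) completes $\Delta$, a contradiction. ∎

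## 3. The conditions are necessary

### Finite index

The Nešetřil–Rödl theorem [9] says that the linearly ordered members of a free amalgamation class form a Ramsey class. That is, for ordered members $A,B$ and finite $q$, there is an ordered member $C$ such that every $q$-colouring of the increasing embeddings $A\to C$ is constant on some ordered copy of $B$.

**Lemma 6.** *Let $\mathcal K$ be locally finite, $K'$ a copy of $K$, $M\subseteq K'$ finite and $v\in\omega$. Let $Z\in\mathcal K$ extend $M$, with $Z\setminus M$ linearly ordered. There is an embedding $Z\to K'$ over $M$ that sends $Z\setminus M$ above $v$, and sends increasing tuples of the same type over $M$ to tuples of the same type over $\{0,\dots,v\}$.*

*Proof.* Extensions of $M$, viewed as structures on their new vertices with relations for the atomic formulas over $M$, form a free amalgamation class. Each tuple of $Z\setminus M$ has finitely many possible types over $\{0,\dots,v\}$. Let $q$ bound their number. Iterating the Nešetřil–Rödl theorem gives an ordered extension $Z'$ that is Ramsey for $Z$, with $q$ colours, simultaneously for all substructures of $Z\setminus M$.

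Embed $v+2$ copies of $Z'$, freely amalgamated over $M$, into $K'$ over $M$. One of them has all its new vertices above $v$. Colour its increasing tuples by their types over $\{0,\dots,v\}$ and apply the Ramsey property. ∎

**Proposition 7.** *If $\mathcal K$ is locally finite and not of finite index, then some big Ramsey degree is infinite.*

*Proof.* Fix a list $X_1,\dots,X_d$ with infinitely many inequivalent bases. Let $A$ be the disjoint union of the $X_i$ and one further vertex. Given $q$, choose $q$ inequivalent bases and a finite set $\mathcal Q$ of tests distinguishing them.

An embedding $(x_1,\dots,x_d,v)$ of $A$ with all $x_i$ above $v$ determines a base on $\{0,\dots,v\}$. Colour it by the set of tests in $\mathcal Q$ that this base passes. Colour the other embeddings arbitrarily.

Let $K'$ be a copy and $(B;B_i)$ one of the chosen bases. Embed $B$ in $K'$, and choose $v\in K'$ of the right type, above $B$ and unrelated to it. Let $Z$ be the free amalgam over $B$ of $B+v$, all the $B_i$, and one witnessing structure for each test in $\mathcal Q$ that the base passes. Extend the given orders to $Z\setminus(B+v)$ and apply Lemma 6 with $M=B+v$.

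The images of the $X_i$ determine a base on $\{0,\dots,v\}$ that passes all those tests. It passes no other test in $\mathcal Q$, because it extends $(B;B_i)$. Thus at least $q$ colours occur in every copy. ∎

### Oscillation

Give $(\omega+1)^\omega$ the product of the order topologies. For $\nu\in\omega^{<\omega}$, let $\nu n$ be $\nu$ followed by $n$.

**Lemma 8.** *Let $X\in\mathcal K$, and assign $f_x\in(\omega+1)^\omega$ to each embedding $x:X\to K$. Suppose that, for every copy $K'$, the closure of $\{f_x:x[X]\subseteq K'\}$ contains points $g_\mu$ $(\mu\in\omega^{<\omega})$ satisfying:*

> (†) *For every $\nu$ there is $b$ such that the sets $V_n=\{g_\mu(b):\mu\sqsupseteq\nu n\}$, $n\in\omega$, are pairwise disjoint finite subsets of $\omega$.*

*Then some big Ramsey degree is infinite.*

*Proof.* Let $g^v$ be obtained from $g$ by replacing all values above $v$ by $0$. This operation is continuous.

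Fix $K'$ and $(g_\mu)$. Call $S\subseteq\omega^{<\omega}$ *large* if it is dense above some $\nu$, meaning that every extension of $\nu$ has an extension in $S$. Every finite partition of a large set has a large part.

A large set $S$ *gives $b$ the value $m$* if $\{\mu\in S:g^v_\mu(b)\ne m\}$ is not large for all sufficiently large $v$. This passes to large subsets. Every large $S$ has a large subset giving $b$ a value. Indeed, either $\{\mu\in S:g_\mu(b)=m\}$ is large for some $m<\omega$, or $S$ gives $b$ the value $0$.

Let $\mathcal T(K')$ be the tree of those $\sigma\in\omega^{<\omega}$ for which some large set gives each $b<|\sigma|$ the value $\sigma(b)$. It has two properties.

(a) *If $\sigma\in\mathcal T(K')$ and $v$ is sufficiently large, then $\sigma\sqsubseteq f_x^v$ for some $x:X\to K'$.* Some $g_\mu^v$ extends $\sigma$, and we use continuity.

(b) *Every node extends to a node with infinitely many immediate successors.* Let $S$ give the values of $\sigma$ and be dense above $\nu$. Take $b$ from (†). For each $n$, shrink the part of $S$ above $\nu n$ so that it gives values to all coordinates up to $\max(b,|\sigma|)$. The value at $b$ lies in $V_n$. So $\sigma$ has infinitely many extensions of one fixed length, which implies (b).

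For a finite or infinite sequence $g$ of natural numbers, let $\hat g$ be the set of sums $\sum_{b\le i}(g(b)+1)$. Let $\operatorname{osc}(g,g',u)$ count the pairs of consecutive elements $m<m'$ of $\hat g\cup\hat g'$ with $m\in\hat g$, $m'\in\hat g'$ and $m'<u$. Let $A$ be the disjoint union of two copies of $X$ and two vertices of a fixed type. Assign to an embedding $(x,x',u,v)$ of $A$ the number $\operatorname{osc}(f_x^v,f_{x'}^v,u)$.

Every copy of $K$ contains a disjoint union of two copies $K',K''$ and infinitely many isolated vertices of the fixed type. Start with infinitely branching nodes $\sigma\in\mathcal T(K')$ and $\sigma'\in\mathcal T(K'')$. In each round, properly extend first $\sigma$ and then $\sigma'$ to infinitely branching nodes, so that the new sums exceed all earlier sums of both sequences. Every round after the first increases $\operatorname{osc}(\sigma,\sigma',\omega)$ by exactly one.

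After any round, choose an isolated vertex $u$ above all the sums, and extend both nodes by an entry at least $u$. Then choose a sufficiently large isolated vertex $v$. By (a), some embedding of $A$ into our copy is assigned the number reached in that round. Thus all sufficiently large numbers occur in every copy. Reducing modulo an arbitrary $q$ shows that $A$ has infinite degree. ∎

**Proposition 9.** *If $\mathcal K$ is not locally finite, then some big Ramsey degree is infinite.*

For universal edge-labelled hypergraphs this is due to [8].

*Proof.* A smallest failure of local finiteness gives distinct $E_0,E_1,\ldots\in\mathcal K$ on a set $X+z$ that agree on $X$ and on $\{z\}$. Put $f_x(b)=n$ if $x\cup\{z\mapsto b\}$ embeds $E_n$, and $f_x(b)=\omega$ if there is no such $n$.

Take disjoint copies $X_\mu$ of $X$ and $z_\nu$ of $z$. Put $E_n$ on $X_\mu+z_\nu$ whenever $\nu n\sqsubseteq\mu$, and add no other relations. Each irreducible substructure embeds in some $E_n$, so this structure embeds in every copy of $K$. Let $g_\mu$ be the function assigned to the image of $X_\mu$. If $b$ is the image of $z_\nu$, then $V_n=\{n\}$. Apply Lemma 8. ∎

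**Proposition 10.** *If $\mathcal K$ is locally finite and not skeletal, then some big Ramsey degree is infinite.*

*Proof.* Let $k\ge2$ be least such that (P$_k$) fails. There are $C\in\mathcal K$ on $B\sqcup X\sqcup\{j\}$, with $|X|=k$, and $D\in\mathcal K$ with $D\sim_X C-j$ and $D|_X=C|_X$, such that
$$\text{no }C'\in\mathcal K\text{ satisfies }C'\sim_X C\text{ and }C'-j=D.\tag{1}$$

*Switching faces off.* For $a\in X$ put $e_a=X-a+j$. Lemma 4, applied to $C-a$ and $e_a$ using (P$_{k-1}$), gives $(C-a)^*$. In any $C'\in\mathcal K$ with $C'-a\sim_{e_a}C-a$ we can therefore *switch $a$ off*: make $C'-a$ equal to $(C-a)^*$, staying in $\mathcal K$, without changing $C'-j$ or $C'-a'$ for $a'\in X-a$.

For $H\subseteq X$, obtain $C_H$ from $C$ by switching off the elements of $X\setminus H$. For $H\ne X$ define $D_H$ as follows. Choose $a\in X\setminus H$. By (P$_{k-1}$) there is $C'\sim_{X-a}C$ in $\mathcal K$ with $C'-j=D$. It satisfies $C'-a\sim_{e_a}C-a$. Switch off the elements of $X\setminus H$ in $C'$ to get $D_H$.

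Thus $C_H-j=C-j$ and $D_H-j=D$. Both $C_H-a$ and $D_H-a$ equal $C-a$ for $a\in H$, and $(C-a)^*$ for $a\notin H$. All these structures $C_H,D_H$ agree with $C$ on $B+j$ and on $X$.

*A family of types.* For each $\nu\in\omega^{<\omega}$, take copies $B_\nu+j_{\nu n}$ $(n\in\omega)$ of $C|_{B+j}$, freely amalgamated over $B_\nu$. Let $M$ be the disjoint union of these structures over all $\nu$.

Given $\vec\mu=(\mu_a)_{a\in X}$ with entries in $\omega^{<\omega}$, put $H(\nu n)=\{a:\nu n\sqsubseteq\mu_a\}$. Define a structure $M_{\vec\mu}$ on $M\sqcup X$ by treating each $\nu$ as follows, and adding no other relations.

- If $H(\nu n)=X$ for some $n$, put $C_{H(\nu n')}$ on $(B_\nu+j_{\nu n'})\cup X$ for every $n'$.
- Otherwise put $D_{H(\nu n')}$ there for every $n'$.

This is an iterated free amalgam, so its finite substructures lie in $\mathcal K$. Moreover, $M_{\vec\mu}-a$ depends only on $\mu_a$.

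*The functions.* List the embeddings $B\to K$ as $y_b$, $b\in\omega$. Say that $w\in K$ *serves* $(x,b)$ if $y_b\cup x|_{X-a}\cup\{j\mapsto w\}$ embeds $C-a$ for every $a\in X$. Let $f_x(b)$ be the least such $w$, or $\omega$ if there is none.

Given a copy $K'$, assume $M\subseteq K'$. Enumerate $M$ and the tuples $\vec\mu$, and order $X$. For each $m$, restrict the first $m$ structures $M_{\vec\mu}$ to $X$ and the first $m$ vertices of $M$, amalgamate them freely over those vertices, and apply Lemma 6 with $v=m$. We obtain embeddings $x^m_{\vec\mu}:X\to K'$ such that
$$\text{the type of }x^m_{\vec\mu}|_{X-a}\text{ over }\{0,\dots,m\}\text{ depends only on }m,\ a,\ \mu_a.\tag{2}$$
Write $x^m_\mu$ when all entries of $\vec\mu$ equal $\mu$. Let $g_\mu$ be the limit of $f_{x^m_\mu}$ along a fixed nonprincipal ultrafilter.

To check (†) at $\nu$, let $y_b$ be the natural map onto $B_\nu$. If $\mu\sqsupseteq\nu n$, then $j_{\nu n}$ serves $(x^m_\mu,b)$ for all large $m$. So $V_n\subseteq\{0,\dots,j_{\nu n}\}$.

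Suppose that $w=g_\mu(b)=g_{\mu'}(b)$, where $\mu\sqsupseteq\nu n$, $\mu'\sqsupseteq\nu n'$ and $n\ne n'$. Choose $\vec\mu$ whose set of entries is $\{\mu,\mu'\}$. For arbitrarily large $m$, the vertex $w$ serves both $(x_\mu^m,b)$ and $(x_{\mu'}^m,b)$. By (2) it then serves $(x^m_{\vec\mu},b)$. But $M_{\vec\mu}$ induces $D$ on $B_\nu\cup X$. For large $m$, the structure induced by $K$ on $B_\nu$, $x^m_{\vec\mu}[X]$ and $w$ therefore contradicts (1). So (†) holds and Lemma 8 applies. ∎

Propositions 7, 9 and 10 prove necessity in Theorem 1.

## 4. A Ramsey theorem for tables

This section does not involve $\mathcal K$. Fix a countable alphabet $\Sigma$ and finite sets $0\in\Sigma_0\subseteq\Sigma_1\subseteq\dots\subseteq\Sigma$.

### Tables and witnesses

A *table of level $n$* is a function $t:\mathcal P(n)\to\Sigma$. Its *root* is $t(\emptyset)$. Let $T(n)$ be the set of these tables, and $R(n)$ the finite set of those with values in $\Sigma_n$. Write $s\sqsubseteq t$ if $t$ extends $s$.

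For a set $Z$ of positions at least $n$, the *slice* $t_n^Z\in T(n)$ is given by $t_n^Z(S)=t(S\cup Z)$. We identify $t\in T(n+1)$ with the pair $(t_n^\emptyset,t_n^{\{n\}})$. Thus $T(n+1)=T(n)^2$ and $R(n)^2\subseteq R(n+1)$.

A *pattern of rank $r\ge2$* is a function $P:[X]^{\le r}\to\Sigma\setminus\{0\}$, where $X$ is a finite ordered set with $|X|\ge r$. We identify order-isomorphic patterns. Fix any set $\mathcal B$ of patterns.

A *family* $\bar t=(t_\lambda)_{\lambda\in\Lambda}$ consists of finitely many tables of a common level $n$. Let $P$ be a pattern of rank $r$ on $X$, and let $\iota:[X]^{<r}\to\Lambda$. A set $I\subseteq n$ is a *witness* for $(P,\iota)$ in $\bar t$ if some $F\in\mathcal B$ of rank $r$ on $I\sqcup X$, with $I$ placed first, extends $P$ and satisfies
$$F(S\cup Y)=t_{\iota(Y)}(S)\qquad(S\subseteq I,\ Y\in[X]^{<r},\ |S|+|Y|\le r).\tag{3}$$
Let $W(\bar t)$ be the set of pairs $(P,\iota)$ having a witness.

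An entrywise extension $\bar t$ of $\bar s$ is *conservative* if $W(\bar t)=W(\bar s)$. It is *quiet*, written $\bar s\preceq\bar t$, if in addition equal entries of $\bar s$ remain equal. A map $h:T(n)\to T(m)$ is *faithful* if it is injective, preserves roots, and satisfies $W(h\bar t)=W(\bar t)$ for all families. We need two facts.

**(F1)** *If a subfamily is extended conservatively and all other entries are extended by zeros, then the whole extension is conservative.*

Indeed, (3) forces $t_{\iota(Y)}(\{i\})\ne0$ for all $i\in I$ and all $Y$. So a witness containing an added position uses only the subfamily.

**(F2)** *If $h:T(n)\to T(m)$ is faithful, then so is $h^2:(u,v)\mapsto(hu,hv)$.*

Consider a family $(u_\lambda,v_\lambda)_\lambda$. A pair $(P,\iota)$ has a witness omitting $n$ exactly when it lies in $W(\bar u)$. It has a witness containing $n$ exactly when $(P^+,\iota^+)$ has a witness in the concatenation of $\bar u$ and $\bar v$. Here $P^+$ extends $P$ to $\{*\}\sqcup X$ by $P^+(Y+*)=v_{\iota(Y)}(\emptyset)$, and $\iota^+$ selects $u_{\iota(Y)}$ at $Y$ and $v_{\iota(Y)}$ at $Y+*$. (If $P^+$ takes the value $0$, there is no such witness.) Both conditions are invariant under $h$.

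### Morphisms

A *morphism* $\Phi$ is a sequence of faithful maps $T(n)\to T(\phi(n))$, $n\in\omega$, such that:

- $\Phi(s,t)\sqsupseteq(\Phi s,\Phi t)$;
- for $t\in T(n)$, every value of $\Phi t$ is a value of $t$ or lies in $\Sigma_{\phi(n)}$.

Morphisms are closed under composition. They preserve $\sqsubseteq$, $\preceq$ and membership in $R=\bigcup_n R(n)$. Induction on the level of $t$, using the first condition, gives
$$(\Phi t)^{\phi[Z]}_{\phi(n)}=\Phi(t_n^Z),\qquad\text{and hence}\qquad(\Phi t)(\phi[Z])=t(Z).\tag{4}$$

A *lift* is a faithful map $h:T(m)\to T(m')$ such that each $h(t)$ extends $t$ using only values from $\Sigma_{m'}$ on the added sets. By (F1), every quiet extension within $R$ is induced by a lift.

Fix a finite index set $\Lambda\neq\emptyset$ and put $\mathbf R=\bigcup_nR(n)^\Lambda$.

**Lemma 11.** *Let $c$ be a finite colouring of $\mathbf R$, and let $\bar s\in\mathbf R$. There are $\bar s^*\succeq\bar s$ in $\mathbf R$ and a colour $\varepsilon$ with the following property. For every $m$ at least the level of $\bar s^*$, some lift $h$ defined on $T(m)$ satisfies $c(h\bar u)=\varepsilon$ whenever $\bar s^*\preceq\bar u\in R(m)^\Lambda$.*

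*Proof.* Quiet extensions preserve equalities. We may therefore discard repetitions and assume that $\bar s=(s_0,\dots,s_{d-1})$ has distinct entries. By the Erdős–Rado theorem, choose a cardinal $\kappa\to(\aleph_1)^{2d}_{\aleph_0}$.

A *condition* is a function from a finite nonempty subset of $\kappa$ to some $R(n)$. Write $q\le p$ if $\operatorname{dom}p\subseteq\operatorname{dom}q$ and $q|_{\operatorname{dom}p}$ extends $p$ conservatively. A *promise* is a triple $(p,\alpha,\varepsilon)$, where $\alpha$ is an increasing $d$-tuple from $\operatorname{dom}p$ and $\varepsilon$ is a colour. A condition $q\le p$ *keeps* it if $c(q(\alpha))=\varepsilon$. A set of promises is *consistent* if, for every finite subset and every $q$ below all its conditions, some $q'\le q$ keeps all promises of that subset.

Given a consistent set, a condition $p$ and a tuple $\alpha$ from its domain, some promise $(p',\alpha,\varepsilon)$ with $p'\le p$ can be added consistently. Suppose not. Running through the colours, we obtain a decreasing sequence of conditions $q_\varepsilon\le p$ and finite sets $\mathcal A_\varepsilon$ of old promises, with $q_\varepsilon$ below the conditions of $\mathcal A_\varepsilon$, such that no $q'\le q_\varepsilon$ both keeps $\mathcal A_\varepsilon$ and has $c(q'(\alpha))=\varepsilon$. By consistency, some $q'$ below the last $q_\varepsilon$ keeps every $\mathcal A_\varepsilon$. The colour $c(q'(\alpha))$ gives a contradiction.

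By transfinite recursion we get a consistent set of promises $(p_\alpha,\alpha,\varepsilon_\alpha)$, one for each $\alpha\in[\kappa]^d$, with $p_\alpha(\alpha)\succeq\bar s$.

Colour $w\in[\kappa]^{2d}$ by the isomorphism type of the ordered set $\bigcup_{\alpha\in[w]^d}\operatorname{dom}p_\alpha$, with $w$, the functions $p_\alpha$ and the colours $\varepsilon_\alpha$ marked. There are countably many types, so there is a homogeneous set $H$ of order type $\omega_1$. For $\alpha\in[H]^d$, list $\operatorname{dom}p_\alpha$ increasingly as $\delta_1(\alpha),\dots,\delta_l(\alpha)$. The number $l$, the values $p_\alpha(\delta_a(\alpha))$, the places of the $\alpha_i$ in this list, and the colour $\varepsilon=\varepsilon_\alpha$ do not depend on $\alpha$. Put $\bar s^*=p_\alpha(\alpha)$.

Choose infinite subsets $H_0<\dots<H_{d-1}$ of $H$. We claim that for $\alpha,\alpha'\in\prod_i H_i$,
$$\delta_a(\alpha)=\delta_b(\alpha')\ \Longrightarrow\ a=b.$$
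Choose $\alpha^1,\alpha^2,\alpha^3\in\prod_i H_i$ such that each pair $(\alpha^x,\alpha^y)$ with $x<y$ compares coordinatewise as $(\alpha,\alpha')$ does. Homogeneity gives $\delta_a(\alpha^2)=\delta_b(\alpha^3)=\delta_a(\alpha^1)=\delta_b(\alpha^2)$, proving the claim. Consequently these conditions $p_\alpha$ agree on common arguments, and $\operatorname{dom}p_\alpha$ meets $H_i$ only in $\alpha_i$.

Given $m$, let $U_i=\{u\in R(m):u\sqsupseteq s_i^*\}$. These sets are disjoint. Choose an injection $\eta$ sending each $U_i$ into $H_i$. Define a condition $q$ of level $m$ on the union of the domains of the $p_\alpha$ with $\alpha\in\prod_i\eta[U_i]$. Put $q(\eta(u))=u$, and elsewhere extend the common value of the $p_\alpha$ by zeros.

By (F1), $q\le p_{\eta(\bar u)}$ whenever $\bar s^*\preceq\bar u\in R(m)^d$. Some $q'\le q$ keeps all these promises. The map $u\mapsto q'(\eta(u))$ extends to the required lift. ∎

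**Lemma 12.** *For every finite colouring $c$ of $\mathbf R$ there is a morphism $\Phi$ such that $c(\Phi\bar s)=c(\Phi\bar t)$ whenever $\bar s\preceq\bar t$ in $\mathbf R$.*

*Proof.* First fix $\bar s$, of level $n$, and apply Lemma 11. Let $\Phi$ be the identity below level $n$. On $T(n)$, use a lift sending $\bar s$ to $\bar s^*$, followed by the lift from Lemma 11. Given $\Phi$ on $T(m)$ with $m\ge n$, define it on $T(m+1)$ as $(\Phi|_{T(m)})^2$ followed by the lift from Lemma 11. By (F2) this is a morphism.

If $\bar s\preceq\bar t\in\mathbf R$, then the image of $\bar t$ just before the last lift lies in $\mathbf R$ and is a quiet extension of $\bar s^*$. Thus $c\circ\Phi$ is constant on the quiet extensions of $\bar s$.

Now list $\mathbf R$ as $\bar s_0,\bar s_1,\dots$ in nondecreasing order of level. Choose $\Phi_l$ as above for $\bar s_l$ and the colouring $c\circ\Phi_0\cdots\Phi_{l-1}$. On each level the compositions $\Phi_0\cdots\Phi_l$ are eventually constant, so they converge to a morphism.

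Each composition $\Xi=\Phi_{l+1}\cdots\Phi_{l'}$ is the identity below the level of $\bar s_l$. So $\bar s_l\preceq\bar t$ implies $\bar s_l\preceq\Xi\bar s_l\preceq\Xi\bar t$. Hence the limit morphism works for every $\bar s_l$. ∎

A *move* is an operation $\pi\bar t=\big((t_{i(\lambda)},t_{i'(\lambda)})\big)_{\lambda\in\Lambda}$ given by two maps $i,i':\Lambda\to\Lambda$. There are finitely many moves. Each raises the level by one and preserves $\mathbf R$.

A *history* is a sequence $(\bar s;\pi_1,\dots,\pi_m)$, where $\bar s\in R(0)^\Lambda$ and the $\pi_l$ are moves. A family $\bar t$ *has* this history if there are $\bar u_0,\dots,\bar u_m=\bar t$ in $\mathbf R$ with $\bar s\preceq\bar u_0$ and $\pi_l\bar u_{l-1}\preceq\bar u_l$ for $1\le l\le m$.

**Theorem 13.** *Given a finite colouring $c$ of $\mathbf R$ and finitely many histories, there is a morphism $\Phi$ such that, for each of these histories, $c\circ\Phi$ is constant on the families having it.*

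*Proof.* For any morphism $\Psi$, (F2) gives $\pi\Psi\bar u\preceq\Psi\pi\bar u$. Also $\bar s\preceq\Psi\bar s$ when $\bar s$ has level $0$. So morphisms preserve histories, and by composing morphisms it suffices to treat one history.

Use induction on $m$. Take $\Phi$ from Lemma 12, which settles the case $m=0$. For $m>0$, apply the induction hypothesis to the history without $\pi_m$ and the colouring $c'(\bar u)=c(\Phi\pi_m\bar u)$, obtaining $\Psi$. Since $\pi_m\Psi\bar u_{m-1}\preceq\Psi\bar u_m$, we have $c(\Phi\Psi\bar u_m)=c'(\Psi\bar u_{m-1})$, which is constant. ∎

## 5. The conditions are sufficient

Let $\mathcal K$ be locally finite, skeletal and of finite index. Fix $A\in\mathcal K$ on $k=\{0,\dots,k-1\}$, where $k\ge1$. We code the embeddings $A\to K$ by families with finitely many histories.

### Finitely many witness sets

A *structure symbol* is the isomorphism type of a linearly ordered member of $\mathcal K$. For finite $Z\subseteq K$, let $\gamma(Z)$ be the symbol of the structure induced on $Z$. An ordered skeleton is described by the symbols of its faces. Let $\mathcal B_0$ be the set of patterns that describe ordered skeleta with no completion. Write $W_0$ for $W$ computed with $\mathcal B_0$.

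For $Z$ above $j\in K$, let $\operatorname{tp}_j(Z)$ be the table $S\mapsto\gamma(S\cup Z)$ on the vertices up to and including $j$. For an embedding $a:A\to K$ put
$$\tau(a,j)=\big(\operatorname{tp}_j(\{x\in a[\lambda]:x>j\})\big)_{\lambda\subseteq k}.$$
For fixed $j$, the set $\Theta_j$ of these families is finite by local finiteness.

**Lemma 14.** *The set $\mathcal W=\{W_0(\tau):j\in K,\ \tau\in\Theta_j\}$ is finite.*

*Proof.* There are finitely many possibilities for the roots of $\tau$, so fix them. A pair in $W_0(\tau)$ has rank $r\le k+1$, since some root must have $r-1$ vertices. Fix $r$, and let $W_I$ be the set of pairs of rank $r$ with witness $I$. As $W_0(\tau)$ is a union of such sets, it suffices to show that finitely many sets $W_I$ occur as $j$, $\tau$ and $I$ vary.

Call a map $\rho:\mathcal P(r-1)\to\mathcal P(k)$ *coherent* if the assignment $S\cup Y\mapsto\tau_{\rho(Y)}(S)$, for $|S|+|Y|\le r$, describes an $r$-skeleton on $I\sqcup(r-1)$. Call it *good* if this skeleton also has a completion. There are finitely many possibilities for the sets of coherent and good maps, so fix these too.

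For good $\rho$, let $B_\rho$ be the canonical completion and $X_\rho$ its restriction to $r-1$. The list $(X_\rho)$ is now fixed. All $B_\rho$ induce on $I$ the canonical completion of the $r$-skeleton of $K|_I$. Hence they form a base for this list.

Consider $(P,\iota)$ of rank $r$ on $X$. For each $(r-1)$-set $Y\subseteq X$, restricting $\iota$ to $\mathcal P(Y)$ gives a map $\rho_Y$. The pattern $P$ and equation (3) define an $r$-skeleton $F$ exactly when $P$ is an $r$-skeleton, $P$ agrees with the selected roots, and all $\rho_Y$ are coherent. In that case $F$ has a completion exactly when:

- $P$ has a completion and all $\rho_Y$ are good; and
- the base passes the test formed by the canonical completion of $P$, with $\mathcal E_\rho$ the increasing enumerations of the sets $Y$ with $\rho_Y=\rho$.

For necessity, take the canonical completion of $F$. For sufficiency, note that every face of $F$ lies in $X$ or in one of the sets $I\cup Y$.

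Thus $W_I$ is determined by the tests that the base passes. Finite index finishes the proof. ∎

### Inserting flags

A *flag* is a pair $(W,\Gamma)$ with $W\in\mathcal W$ and $\Gamma\subseteq\mathcal P(k)$. The number $N$ of flags is finite. Let $\Sigma$ consist of $0$, the structure symbols and the flags.

Let $\mathcal B_1$ consist of the patterns $F$ of rank $r$ on $\{*\}\sqcup X$ for which there are $W\in\mathcal W$ and $(P,\iota)\in W$, of rank $r$ on $X$, such that:

- $F$ extends $P$;
- for each $Y\in[X]^{<r}$, the value $F(Y+*)$ is a flag $(W,\Gamma_Y)$ with $\iota(Y)\in\Gamma_Y$.

We use Section 4 with $\mathcal B=\mathcal B_0\cup\mathcal B_1$.

Immediately before each $j\in K$ insert *new* positions $(j,\tau)$, one for each $\tau\in\Theta_j$. Identify the resulting order with $\omega$. The vertices of $K$ are now the *old* positions; $\gamma$, $\operatorname{tp}_j$ and $\tau(a,j)$ still refer only to them. Define $\beta:[\omega]^{<\omega}\to\Sigma$ by
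$$\beta(Z)=\gamma(Z)\quad\text{for }Z\text{ old},$$
$$\beta\big(Z+(j,\tau)\big)=\big(W_0(\tau),\{\lambda:\tau_\lambda=\operatorname{tp}_j(Z)\}\big)\quad\text{for }Z\text{ old and above }j.$$
All other values are $0$.

**Lemma 15.** *Let $P$ be a pattern of rank $r$ on $X$, and let $Z_Y$ $(Y\in[X]^{<r})$ be finite sets of old positions at least $n$. Suppose that $n-1$ is old or that $n$ belongs to some $Z_Y$. If $(P,\mathrm{id})$ has a witness in $(\beta_n^{Z_Y})_Y$, then it has a witness consisting of old positions, with pattern in $\mathcal B_0$.*

*Proof.* Let $I$ be a witness with pattern $F$. The singletons of $X$ carry structure symbols. A singleton $\{i\}\subseteq I$ does so exactly when $i$ is old. Hence we are done if $F\in\mathcal B_0$.

Otherwise $I$ consists of a new position $(j,\tau)$ followed by a set $I'$ of old positions. Since $F$ has no zero values, $I'$ and all $Z_Y$ lie above $j$. Either hypothesis on $n$ now gives $j<n$.

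Let $P'$ be the restriction of $F$ to $I'\sqcup X$. By the definitions of $\mathcal B_1$ and $\beta$, there is $\iota'$ with $(P',\iota')\in W_0(\tau)$ and
$$\tau_{\iota'(S\cup Y)}=\operatorname{tp}_j(S\cup Z_Y)\qquad(S\subseteq I',\ Y\subseteq X,\ |S|+|Y|<r).$$
Let $I_0$ be a witness for $(P',\iota')$ in $\tau$, with pattern $F_0\in\mathcal B_0$. It consists of old positions at most $j$.

For $S_0\subseteq I_0$, $S\subseteq I'$ and $Y\in[X]^{<r}$ of total size at most $r$, we have $F_0(S_0\cup S\cup Y)=\gamma(S_0\cup S\cup Z_Y)$. If $|S|+|Y|<r$, this follows from the display. Otherwise $S_0=\emptyset$, and it holds because $F_0$ extends $P'$. So $I_0\cup I'$ is the required witness. ∎

### Histories of embeddings

Fix a flag $\star$. Let $a:A\to K$ be an embedding and $n_a=\max a[k]+1$. For $n\le n_a$, the *state* $\bar t(a,n)$ is the family of the following tables of level $n$:

- the slices $\beta_n^{a[\lambda]\setminus n}$, for $\lambda\subseteq k$;
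- the *constants* $[\sigma]$, for $\sigma$ a flag or $0$, with root $\sigma$ and all other values $0$;
- for each $l<k$, a *marker* with value $\star$ at $\{a(l)\}$ if $a(l)<n$, and all other values $0$.

All states have the same finite index set. By local finiteness we can choose the finite sets $\Sigma_n$ so that all states lie in $\mathbf R$.

**Lemma 16.** *There is a finite set of histories such that every final state $\bar t(a,n_a)$ has one of them.*

*Proof.* We show that every step from $n$ to $n+1$ is quiet or a move, and that boundedly many steps are not quiet. Put $Z_\lambda=a[\lambda]\setminus n$.

*Case 1: $n=a(l)$.* The slice indexed by $\lambda$ becomes the pair of slices indexed by $\lambda\setminus\{l\}$ and $\lambda\cup\{l\}$. Marker $l$ is paired with $[\star]$. The remaining entries are paired with $[0]$. This is a move.

In the other cases, constants and markers are extended by zeros, so they take part in no witness containing $n$. Their roots also differ from those of the slices. To check quietness we therefore need only consider slices.

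*Case 2: $n=j$ is old and not in $a[k]$.* Put $\tau=\tau(a,j)$ and $i=(j,\tau)$, so that $i<n$.

If the slices indexed by $\lambda$ and $\lambda'$ agree at level $n$, then their flags at $\{i\}$ agree. Hence $\operatorname{tp}_j(Z_\lambda)=\operatorname{tp}_j(Z_{\lambda'})$. By the definition of $\beta$, the table $\operatorname{tp}_j(Z)$ determines $\beta^Z_{n+1}$. So the slices still agree at level $n+1$.

If $(P,\iota)$ has a witness among the slices at level $n+1$, then $(P,\iota)\in W_0(\tau)$ by Lemma 15. Hence $\{i\}$ is already a witness at level $n$, with pattern in $\mathcal B_1$. The step is quiet.

*Case 3: $n$ is new.* The slice indexed by $\lambda$ is paired with the constant $[\beta(Z_\lambda+n)]$, so the step is a move.

Suppose that an earlier new position $n'$ had the same sets $Z_\lambda$, and $\beta(Z_\lambda+n')=\beta(Z_\lambda+n)$ for all $\lambda$. Then equal slices remain equal. All slices vanish on $\{i,n\}$ for $i<n$, so a witness containing $n$ must be $\{n\}$. In that case $\{n'\}$ is also a witness. The step is therefore quiet.

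Thus at most $k+k(N+1)^{2^k}$ steps are not quiet. There are finitely many histories of at most this length. ∎

### Returning to $K$

For a morphism $\Phi$, let $\Phi\beta=\bigcup_n\Phi(\beta_n^\emptyset)$. For $j\in K$, let $\Phi^*(j)$ be the restriction of $\Phi\beta$ to level $\phi(j)+1$. Let $G$ be the countable set of all tables $\Phi^*(j)$.

**Lemma 17.** *There is a map $\theta:G\to K$ such that $\theta\circ\Phi^*$ is an embedding $K\to K$ for every morphism $\Phi$.*

*Proof.* For every $\Phi$ and finite $e\subseteq K$, declare $\Phi^*[e]$ a face, carrying the structure transported from $K|_e$. Call $n$ the *last position* of a table of level $n+1$. By (4), the symbol of a nonempty face is the value of its longest member on the set of last positions of its members. So these structures are well defined and compatible under restriction.

Let $V\subseteq G$ be finite with $|V|>r\ge2$, and suppose that all its subsets of size at most $r$ are faces. Since all pairs are faces, $V$ is a $\sqsubseteq$-chain. Its $r$ longest members form a face $\Phi^*[e]$. Then all members of $V$ are restrictions of $\Phi\beta$, and the $r$-skeleton on $V$ is read from $\Phi\beta$ at their last positions.

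Suppose that this skeleton is an obstruction. Put $n=\min e$ and $P=\gamma|_{\mathcal P(e)}$. By (4), the last positions of $V\setminus\Phi^*[e]$ form a witness for $(P,\mathrm{id})$ in $(\Phi(\beta_n^Y))_{Y\subsetneq e}$. By faithfulness there is a witness in $(\beta_n^Y)_{Y\subsetneq e}$. Lemma 15 then gives a finite substructure of $K$ whose $r$-skeleton has no completion, which is absurd.

Since $\mathcal K$ is skeletal, every finite part of $G$ has a completion. By local finiteness and König's lemma, $G$ has a completion whose finite substructures lie in $\mathcal K$. Let $\theta$ embed it in $K$. ∎

*Proof of sufficiency in Theorem 1.* Let $\chi$ be a finite colouring of the embeddings $A\to K$.

The family $\Phi\bar t(a,n_a)$ determines the map $\Phi^*\circ a$. Indeed, the images of marker $l$ and of $[0]$ agree at level $\phi(a(l))$ and, by injectivity, differ at the next level. This recovers $\phi(a(l))$. Restricting the image of the slice indexed by $\emptyset$ then recovers $\Phi^*(a(l))$.

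We may therefore define
$$c\big(\Phi\bar t(a,n_a)\big)=\chi(\theta\circ\Phi^*\circ a)$$
for all $\Phi$ and $a$, and extend $c$ arbitrarily to a finite colouring of $\mathbf R$. Apply Theorem 13 to the histories from Lemma 16, obtaining $\Phi$. On the copy $\theta\Phi^*[K]$, the number of values of $\chi$ is at most the number of these histories. This bound does not depend on $\chi$. ∎

## 6. Proofs of the corollaries

A *subtest* is obtained from a test by keeping some of its embeddings and restricting $Q$ to the union of their images. A base that passes a test passes its subtests. For a fixed list in a locally finite class, there are finitely many isomorphism types of subtests with a bounded number of embeddings.

A base and a test prescribe structures on $B$, on $Q$ and on the sets $B\cup e[X_i]$. If these prescriptions conflict, the base fails a subtest with two embeddings. Otherwise they generate a partial structure, and the base passes exactly when it has a completion.

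**Lemma 18.** *Let $\mathcal K$ be locally finite and skeletal. If, for each $r$, the minimal obstructions that are $r$-skeleta have bounded size, then $\mathcal K$ has finite index.*

*Proof.* Fix a list, and suppose that a base fails a test without conflicting prescriptions. The resulting partial structure contains a minimal obstruction, which is an $r$-skeleton on a set $V$. This set is not a face, so it meets both $B$ and $Q$.

Every nonempty subset of $V\cap Q$ of size less than $r$ forms a face together with a vertex of $V\cap B$. It therefore lies in the image of one of the embeddings. Since $V$ is not a face, $|V\cap Q|\ge r$, and hence $r\le1+\max_i|X_i|$. Thus $|V|$ is bounded in terms of the list.

Keeping one embedding for each of these subsets gives a failed subtest with boundedly many embeddings. So finitely many tests determine the equivalence class of a base. ∎

The *free filling* of a partial structure is the union of the structures on its faces. It is a completion if it lies in $\mathcal K$.

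*Proof of Corollary 2.* Cliques are irreducible, so $\mathcal K$ is a free amalgamation class. If $A$ is the free filling of an obstruction, then $A^{\le r}$ contains a member of $\mathcal F_r$ on some set $V$, with $r\ge2$. Every $r$-subset of $V$ supports a tuple of a relation, so it is a face. The $r$-skeleton on $V$ is therefore an obstruction contained in the given one. Apply Lemma 18 and Theorem 1. ∎

*Proof of Corollary 3.*

**Parts 1 and 2.** A single complete hypergraph is covered by Corollary 2. Otherwise let $F$ be an incomplete member of $\mathcal F$, or the structure in part 2. Take as faces the subsets of the supports of its relation tuples, with the structures induced by $F$. This is an obstruction and is not a skeleton. It is minimal, because the free filling of any proper part lies in $\mathcal K$. Apply Theorem 1.

**Part 3.** Local finiteness is automatic. Let $n\ge2$ bound the arities and the sizes of the forbidden structures, and let $s$ be the number of structures on an $n$-set. Consider the following decidable condition:

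> All (P$_k$) hold for structures $C$ with at most $sn$ vertices.

By Lemma 5 it holds if $\mathcal K$ is skeletal. Conversely, assume it. The proof of Lemma 4 gives the conclusion of that lemma for all $C$ with at most $n$ vertices, since the amalgams used have at most $sn$ vertices. So completable ordered partial structures with at most $n$ vertices have canonical completions.

If all restrictions of an ordered partial structure to at most $n$ vertices are completable, then the union of their canonical completions is a completion, by the choice of $n$. Hence minimal obstructions have at most $n$ vertices. The proof of Lemma 5 now shows that they are skeleta.

Thus the displayed condition is equivalent to being skeletal, and by Lemma 18 it implies finite index. Apply Theorem 1.

**Part 4.** Consider graphs whose edges are red or blue, with non-edges allowed. For $n\ge3$, let $F_n$ be the complete graph whose red edges form the toroidal grid $C_n\,\square\,C_n$ and whose other edges are blue. The red graphs are connected and 4-regular, so no $F_n$ embeds in another. Forbidding $\{F_n:n\in M\}$, for infinite $M$, therefore gives continuum many distinct classes, none finitely constrained.

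Each class is locally finite. It is skeletal, because the free filling of an obstruction contains a forbidden $F_n$, all of whose pairs are faces.

For finite index, fix a list and put $d=\sum_i|X_i|$ and $g=(16d)^2$. Suppose that a base fails a test without conflicting prescriptions. The free filling contains a forbidden $F_n$ on $I\sqcup J$, with nonempty $I\subseteq B$ and $J\subseteq Q$. Each vertex of $J$ lies in the image of an embedding of the test. So the vertices of $J$ have at most $d$ distinct red neighbourhoods in $I$. Hence at most $16d$ red edges join $I$ to $J$, and at most $16d$ rows and columns of the grid meet both sets.

If $n>16d$, the remaining lines include a row and a column, so they all lie on the same side. The other side then has at most $g$ vertices. If $n\le16d$, both sides have at most $g$ vertices.

Consequently a base fails a test if and only if it fails a subtest with at most $g$ embeddings, or one of its restrictions to at most $g$ vertices fails the test. Its equivalence class is thus determined by finitely many tests and by the set of isomorphism types of these restrictions. So the class has finite index, and Theorem 1 applies. ∎
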